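# An inverse Littlewood–Offord theorem for exponentially small probabilities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose that a uniformly random subset sum of $w_1,\dots,w_n$ takes some value with probability $\rho$. The inverse theorems of Tao–Vu and Nguyen–Vu describe the $w_i$ when $\rho\ge n^{-O(1)}$. We prove an inverse theorem, with a matching converse, for all $\rho$ and in every abelian group. As consequences, the number of distinct subset sums is at most $\rho^{-O(1)}$, and the polynomial Freiman–Ruzsa conjecture holds for proper Hilbert cubes. The main new step uses the Kane–Tao energy bound on $\{0,1\}^n$ to lift an approximate subgroup of a high-dimensional torus to Euclidean space, at a cost independent of the dimension.

## 1. Introduction

Let $G$ be an abelian group and $w=(w_1,\dots,w_n)\in G^n$. Let $\xi$ be uniform on $\{0,1\}^n$, and put
$$S=\sum_i\xi_iw_i,\qquad \rho(w)=\max_{x\in G}\mathbb P(S=x).$$
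Let $R(w)$ be the set of all subset sums, that is, the *Hilbert cube* generated by $w$. It is *proper* if $|R(w)|=2^n$. For $T\subseteq[n]$ write $w_T=(w_i)_{i\in T}$. Logarithms are natural. The letter $C$ and all implied constants are absolute.

### Previous results

**Inverse theorems.** The inverse Littlewood–Offord problem asks for the structure that makes $\rho(w)$ large. Tao and Vu [17, 18] introduced it for use in random matrix theory. The sharpest structure theorem is due to Nguyen and Vu [11]. Suppose that $G$ is torsion-free, $\rho=\rho(w)\ge n^{-A}$ and $n^\varepsilon\le m\le n$. Then all but $m$ of the $w_i$ lie in a generalized arithmetic progression of rank $r=O_{A,\varepsilon}(1)$ and size
$$O_{A,\varepsilon}\big(\rho^{-1}m^{-r/2}\big).\tag{1}$$

For much smaller $\rho$, the results we know of give less structure.

- The least common denominator of Rudelson and Vershynin [14] works at exponential scales, but detects only approximate one-dimensional structure.
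- Ferber, Jain, Luh and Samotij [2] count the relevant vectors for $\rho\ge\exp(-c\sqrt{n\log n})$, without describing them.
- A maximal dissociated subsequence puts every $w_i$ in a progression of rank at most $\log_2(1/\rho)$ and size at most $\rho^{-\log_23}$. This containment does not account for the size of $\rho$.

**Subset sums.** Motivated by bin packing, Nederlof, Pawlewicz, Swennenhuis and Węgrzycki [10] proved that, for real $w$, the bound $\rho(w)\ge2^{-\varepsilon n}$ implies $|R(w)|\le2^{\delta(\varepsilon)n}$, where $\delta(\varepsilon)\to0$ as $\varepsilon\to0$. The best bound we know of is $\delta=O(\sqrt\varepsilon)$, due to Jain, Sah and Sawhney [6]. They conjectured a linear bound, namely $\delta\le2\varepsilon$.

**Additive energy.** Let $E(A)$ be the number of solutions of $a_1+a_2=a_3+a_4$ in $A$. Kane and Tao [7] proved that
$$E(A)\le|A|^{\log_26}\qquad\text{for all }A\subseteq\{0,1\}^n\subset\mathbb Z^n.\tag{2}$$
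Homomorphic images of the cube can have much larger energy. The polynomial Freiman–Ruzsa conjecture predicts that any set with $E(A)\ge|A|^3/K$ is explained by a convex progression of rank $O(\log K)$, with losses $K^{O(1)}$. The best general result, due to Raghavan [12], has $\log K\log\log K$ in place of $\log K$.

### New results

A *relation lattice* for $w_T$ is any subgroup $M\le\mathbb Z^T$ such that $\sum_{i\in T}z_iw_i=0$ for all $z\in M$. Its *corank* is $|T|-\operatorname{rank}M$. Its *determinant* is its covolume in its own span, with $\det\{0\}=1$.

**Theorem 1.** *Let $0<\rho\le\rho(w)$, let $h=\log(e/\rho)$, and let $m\ge2h$. Put*
$$d=1+\frac{h}{\log(m/h)}.$$
*There are a set $T\subseteq[n]$ with $|T|\ge n-m$ and a relation lattice $M$ for $w_T$ such that*
$$\operatorname{corank}M\le Cd,\qquad \det M\le e^{Cd}\rho^{-1}.$$
*Conversely, every relation lattice $M$ of corank $k$ for $w_T$ forces $\rho(w_T)\ge14^{-k}/\det M$. In particular, for every $w$,*
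$$\log\frac1{\rho(w)}\ \asymp\ \min_M\big(\operatorname{corank}M+\log\det M\big),\tag{3}$$
*where $M$ ranges over the relation lattices for $w$.*

To compare this with (1), call $P=F+\phi(\mathcal E\cap\mathbb Z^r)$ a *convex progression of rank $r$* if $F\le G$ is a finite subgroup, $\phi:\mathbb Z^r\to G$ is a homomorphism, and $\mathcal E$ is an ellipsoid centred at $0$. Its *volume* is $\operatorname{vol}P=|F|\,|\mathcal E\cap\mathbb Z^r|$, which is at least $|P|$. If $G$ is torsion-free, then $F$ is trivial.

**Theorem 2.** *In the notation of Theorem 1, suppose that $m\ge4h$. Then all but at most $m$ of the $w_i$ lie in a convex progression $P$ of rank $r\le Cd$ with*
$$\operatorname{vol}P\le e^{Cd}\,\rho^{-1}\Big(\frac rm\Big)^{r/2}.\tag{4}$$

The last factor is $1$ when $r=0$. If $\rho\ge n^{-A}$ and $m\ge n^\varepsilon$, then $d=O_{A,\varepsilon}(1)$, and the discrete John theorems of [19] turn (4) into (1). In general $e^{Cd}=O(\rho^{-o(1)})$ whenever $\log(e/\rho)=o(m)$. Section 7 shows that the rank bound is sharp up to a constant factor, and that no fixed power of $\rho$ can be saved in (4).

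**Theorem 3.** *For every $w$ we have $|R(w)|\le\rho(w)^{-C}$. Moreover, the set $T$ in Theorem 1 satisfies $|R(w_T)|\le e^{O(d)}\rho^{-2}$.*

Thus $\delta(\varepsilon)=O(\varepsilon)$, the order conjectured in [6]. As observed there, this improves the saving in the exponent of the bin packing algorithm of [10], with $b$ bins, from $\widetilde\Omega(b^{-12})$ to $\widetilde\Omega(b^{-6})$. We obtain the conjectured constant $2$ only asymptotically, and only after deleting $m$ terms.

**Theorem 4.** *Let $\mu$ be the law of $S$, and suppose that $\|\mu*\mu\|_2^2\ge\|\mu\|_2^2/K$ with $K\ge2$. Then there is a convex progression of rank $O(\log K)$ and volume at most $K^{O(1)}\|\mu\|_2^{-2}$, some translate of which has $\mu$-measure at least $1/2$.*

*In particular, a proper Hilbert cube $R$ with $|R+R|\le K|R|$ is covered by $2K$ translates of a convex progression of rank $O(\log K)$ and volume $K^{O(1)}|R|$.*

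Here the norms use counting measure, so for a proper cube the hypothesis reads $E(R)\ge|R|^3/K$.

### Method

As in Halász [5] and Nguyen–Vu [11], we start from a level set of the Fourier transform of $S$. At a suitable level it is a set of small doubling in the torus $\mathbb T^n$, where $\mathbb T=\mathbb R/\mathbb Z$. We study this set of frequencies directly.

The usual pigeonhole way to lift it to $\mathbb R^n$ (rectification; see [1]) loses a factor exponential in $n$. In Section 3 we avoid this loss by applying (2) to the pattern of large coordinates. The weak polynomial Freiman–Ruzsa theorem then gives a lattice of frequencies of low rank. A reverse Minkowski inequality finds a dense sublattice in it, and the relations orthogonal to that sublattice form $M$. Reverse Minkowski inequalities were used in Freiman theory earlier by Lovett and Regev [9], to construct a counterexample.

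## 2. Tools

We use the Plünnecke–Ruzsa inequality, Ruzsa's covering lemma and the Balog–Szemerédi–Gowers theorem in their standard forms [16]. Besides (2), we use two deep theorems.

**Theorem A** (Gowers–Green–Manners–Tao [3, Theorem 1.3], building on [4]). *Let $U\subset\mathbb Z^N$ be finite and nonempty, with $|U+U|\le K|U|$ and $K\ge2$. Then some affine subspace of dimension $O(\log K)$ contains at least $K^{-O(1)}|U|$ points of $U$.*

A lattice is *stable* if it has determinant $1$ and all its sublattices have determinant at least $1$.

**Theorem B** (Regev–Stephens-Davidowitz [13, Section 6], with Klartag–Lehec [8]). *A stable lattice of rank $k$ has covering radius $O(\sqrt k)$.*

In [13] the covering radius is bounded by $O(\sqrt k)$ times the slicing constant, and in [8] the slicing constant is shown to be bounded.

We need (2) in terms of Shannon entropy $H$.

**Lemma 5.** *If $X,X'$ are independent and identically distributed on $\{0,1\}^k$, then*
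$$H(X+X')-H(X)\ge\tfrac25H(X).$$

*Proof.* Put $a=H(X)$ and $b=H(X+X')$, and fix $\varepsilon>0$. Take $N$ independent copies of $(X,X')$.

Let $A\subseteq\{0,1\}^{kN}$ consist of the $X$-sequences whose probability lies between $e^{-N(a+\varepsilon)}$ and $e^{-N(a-\varepsilon)}$. Let $A^+$ consist of the $(X+X')$-sequences of probability at least $e^{-N(b+\varepsilon)}$. Then $|A|\le e^{N(a+\varepsilon)}$ and $|A^+|\le e^{N(b+\varepsilon)}$.

By the law of large numbers, for large $N$ at least $\frac12e^{2N(a-\varepsilon)}$ pairs in $A^2$ have their sum in $A^+$. Cauchy–Schwarz and (2) give
$$\tfrac14e^{4N(a-\varepsilon)-N(b+\varepsilon)}\le E(A)\le e^{N(a+\varepsilon)\log_26}.$$
Let $N\to\infty$ and then $\varepsilon\to0$. We get $b-a\ge(3-\log_26)a\ge\frac25a$. ∎

For a lattice $\Lambda$ put $g(\Lambda)=\sum_{v\in\Lambda}e^{-|v|^2}$. A sublattice $\Lambda'$ is *primitive* if $\Lambda'=\Lambda\cap\operatorname{span}\Lambda'$. In that case $\Lambda/\Lambda'$ denotes the projection of $\Lambda$ orthogonal to $\Lambda'$, and $\det\Lambda=\det\Lambda'\cdot\det(\Lambda/\Lambda')$.

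**Lemma 6.** *Every lattice $\Lambda$ of rank $k$ has a primitive sublattice $\Lambda'$, possibly zero, with $g(\Lambda)\le e^{O(k)}/\det\Lambda'$.*

*Proof.* First let $\Sigma$ be stable of rank $s$. Its Voronoi cells have volume $1$. By Theorem B, every $x$ in the cell of $v\in\Sigma$ satisfies $|x|^2\le2|v|^2+O(s)$. So for $0<\alpha\le1$,
$$g(\alpha\Sigma)\le e^{O(s)}\int_{\mathbb R^s}e^{-\alpha^2|x|^2/2}\,dx=e^{O(s)}\alpha^{-s}.$$
For $\alpha>1$ we have $g(\alpha\Sigma)\le g(\Sigma)\le e^{O(s)}$.

Now take the canonical filtration $0=\Lambda_0\subset\dots\subset\Lambda_l=\Lambda$ (see [13, Section 2]). Its members are primitive, and $\Lambda_j/\Lambda_{j-1}=\alpha_j\Sigma_j$, where $\Sigma_j$ is stable and $\alpha_1<\dots<\alpha_l$.

By Poisson summation, a translate of a lattice has Gaussian mass at most that of the lattice. Hence $g(\Lambda)\le\prod_jg(\alpha_j\Sigma_j)$; see [13, Lemma 2.3]. Let $j$ be the last index with $\alpha_j\le1$, or $j=0$ if there is none. Then
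$$g(\Lambda)\le e^{O(k)}\prod_{i\le j}\alpha_i^{-\operatorname{rank}\Sigma_i}=\frac{e^{O(k)}}{\det\Lambda_j}.\qquad∎$$

## 3. Dimension-free rectification

Write $\|x\|$ for the distance from $x\in\mathbb T$ to $0$. For a finite nonempty set $B\subset\mathbb T^n$, put
$$\delta_i(B)=\frac1{|B|}\sum_{\theta\in B}\|\theta_i\|^2 .$$

**Lemma 7.** *Suppose that $|B+B|\le e^D|B|$. Let $T\subseteq[n]$, and put*
$$\Delta=1+D+\sum_{i\in T}\delta_i(B)^{4/3}.\tag{5}$$
*Then there is $B'\subseteq B$ with $|B'|\ge e^{-O(\Delta)}|B|$ such that $\|\theta_i-\theta_i'\|<1/4$ for all $\theta,\theta'\in B'$ and all $i\in T$.*

The sharp exponent of $\rho$ in Theorem 1 depends on the exponent $4/3$ being larger than $1$.

*Proof.* For $|s|\le1/20$, partition $\mathbb T$ into the five arcs
$$I_j(s)=s+\tfrac j5+\big[-\tfrac1{10},\tfrac1{10}\big),\qquad 0\le j\le4.$$
Let $\kappa_s(x)\in\{0,1\}^4$ be the vector of indicators of the events $x\in I_1(s),\dots,x\in I_4(s)$. It determines the arc containing $x$, and it vanishes when $\|x\|<1/20$.

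Choose $s$ uniformly from $[-1/20,1/20]$. We claim that for all $x,y\in\mathbb T$,
$$\mathbb P_s\big(\kappa_s(x+y)\ne\kappa_s(x)+\kappa_s(y)\big)\le40^3\big(\|x\|^2\|y\|+\|x\|\,\|y\|^2\big).\tag{6}$$
By symmetry assume $\|y\|\le\|x\|$. There are three cases.

- If $\|x\|<1/40$, all three vectors vanish.
- If $\|y\|\ge1/40$, the right side is at least $1$.
- Otherwise $\|y\|<1/40\le\|x\|$, so $\kappa_s(y)=0$. Failure then requires an endpoint of the partition on the short arc from $x$ to $x+y$. This has probability at most $10\|y\|\le40^3\|x\|^2\|y\|$.

Now let $\theta,\theta'$ be independent and uniform on $B$, and write $\delta_i=\delta_i(B)$. We have $\mathbb E\|\theta_i\|\le\delta_i^{1/2}$. Averaging (6), we can therefore fix $s_i$, for each $i\in T$, so that
$$W_i=\kappa_{s_i}(\theta_i+\theta'_i)-\kappa_{s_i}(\theta_i)-\kappa_{s_i}(\theta'_i)$$
is nonzero with probability $p_i=O(\delta_i^{3/2})$. The variable $W_i$ takes at most $125$ values, so
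$$H(W_i)\le p_i\log(125e/p_i)=O(p_i^{8/9})=O(\delta_i^{4/3}).$$

Define $\kappa(\theta)=(\kappa_{s_i}(\theta_i))_{i\in T}\in\{0,1\}^{4|T|}$. Put
$$X=\kappa(\theta),\qquad X'=\kappa(\theta'),\qquad Y=\kappa(\theta+\theta'),\qquad W=(W_i)_{i\in T}.$$
Then $X+X'=Y-W$. By Lemma 5 and the data processing inequality for mutual information,
$$\tfrac25H(X)\le I(X;X+X')\le I(X;Y)+H(W)\le I(\theta;\theta+\theta')+\sum_{i\in T}H(W_i).$$
Also $I(\theta;\theta+\theta')=H(\theta+\theta')-\log|B|\le D$. Thus $H(X)=O(\Delta)$.

Some value of $X$ has probability at least $e^{-H(X)}$. Let $B'$ be the corresponding fibre of $\kappa$ in $B$. For each $i\in T$, the $i$th coordinates of its elements lie in a single arc of length $1/5$. ∎

## 4. From frequencies to relations

In this section $G$ is finite and generated by the $w_i$. Put
$$\Theta=\{(\chi(w_1),\dots,\chi(w_n)):\chi\in\operatorname{Hom}(G,\mathbb T)\}\le\mathbb T^n,\qquad q(\theta)=\sum_i\|\theta_i\|^2.$$
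We identify $\Theta$ with the dual group of $G$. The function $\sqrt q$ is even and subadditive, and we use the same notation $q$ on $\mathbb T^T$. The Fourier transform of the law of $S$ has modulus
$$\psi(\theta)=\prod_i|\cos\pi\theta_i|\le e^{-\pi^2q(\theta)/2}\le e^{-4q(\theta)}.\tag{7}$$

**Proposition 8.** *Let $B\subseteq\Theta$ be nonempty with $|B+B|\le e^D|B|$. Let $T\subseteq[n]$, and define $\Delta$ by (5). Then $w_T$ has a relation lattice $M$ of corank $O(\Delta)$ such that*
$$\frac1{|\Theta|}\sum_{\theta\in B}e^{-4q(\theta)}\le\frac{e^{O(\Delta)}}{\det M}.$$

*Proof.* A subscript $T$ denotes projection to $\mathbb T^T$. Let $L\le\mathbb Z^T$ be the lattice of all relations of $w_T$. It has full rank. Characters of a subgroup of $G$ extend to $G$, so
$$\Theta_T=L^*/\mathbb Z^T,\qquad|\Theta_T|=\det L,$$
where $L^*$ is the dual lattice.

*Step 1: lift.* Take $B'$ from Lemma 7. By Plünnecke–Ruzsa,
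$$|3B-2B|\le e^{5D}|B|\le e^{O(\Delta)}|B'|.$$
By Ruzsa's covering lemma, each of $B$ and $2B-2B$ is covered by $e^{O(\Delta)}$ translates of $B'-B'$.

Every element of $(B'-B')_T$ has a unique representative in $(-\frac14,\frac14)^T$. Let $U\subset L^*$ be the set of these representatives. Reduction modulo $\mathbb Z^T$ is injective on $U+U$ and maps it into $(2B-2B)_T$. Hence $|U+U|\le e^{O(\Delta)}|U|$.

*Step 2: reduce the rank.* Apply Theorem A in the lattice $L^*$. It gives a subspace $V\le\mathbb R^T$ of dimension $O(\Delta)$, and a set $U'\subseteq U$ inside one coset of $V$, with $|U'|\ge e^{-O(\Delta)}|U|$. The set $U$ meets at most $|U+U'|/|U'|\le e^{O(\Delta)}$ cosets of $V$.

Put $\Lambda=L^*\cap V$. Split $U$ according to cosets of $V$, and combine this with the covering of $B$ from Step 1. We obtain a partition of $B_T$ into $e^{O(\Delta)}$ classes with the following property. If $\eta,\eta'$ lie in one class, then $\eta-\eta'$ is represented by a vector $v\in\Lambda\cap(-\frac12,\frac12)^T$. In particular, $|v|^2=q(\eta-\eta')$.

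In each class, fix an element $\eta'$ minimizing $q$. The map $\eta\mapsto v$ is injective on the class, and $|v|^2\le4q(\eta)$. So the sum of $e^{-4q(\eta)}$ over the class is at most $g(\Lambda)$. Each element of $\Theta_T$ has $|\Theta|/|\Theta_T|$ preimages in $\Theta$, and projection does not increase $q$. Therefore
$$\frac1{|\Theta|}\sum_{\theta\in B}e^{-4q(\theta)}\le\frac1{|\Theta_T|}\sum_{\eta\in B_T}e^{-4q(\eta)}\le\frac{e^{O(\Delta)}g(\Lambda)}{\det L}.\tag{8}$$

*Step 3: dualize.* Lemma 6 gives a primitive sublattice $\Lambda'\le\Lambda$ with $g(\Lambda)\le e^{O(\Delta)}/\det\Lambda'$. It is also primitive in $L^*$. Let $M=L\cap(\Lambda')^\perp$. This is a relation lattice of corank $\operatorname{rank}\Lambda'=O(\Delta)$. It is the dual of $L^*/\Lambda'$, so $\det M=\det L\cdot\det\Lambda'$. Substituting in (8) completes the proof. ∎

## 5. Consequences of a relation lattice

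**Lemma 9.** *Let $G$ be any abelian group, and let $M$ be a relation lattice of corank $k$ for $w_T$.*

*(a) There is a convex progression of rank $k$ and volume at most $7^k\det M$, some translate of which contains $\sum_{i\in T}\xi_iw_i$ with probability at least $1/2$. If $k=0$, the probability is $1$.*

*(b) For every $u>0$ there is a convex progression of rank $r\le k$ and volume at most $(49k/u)^{r/2}\det M$ that contains $w_i$ for all but at most $u$ indices $i\in T$.*

*(c) $|R(w_T)|\le2^k(\det M)^2$.*

*Proof.* Write $\omega(z)=\sum_{i\in T}z_iw_i$. Let $\overline M=\mathbb Z^T\cap\operatorname{span}M$, and let $\Pi$ be the orthogonal projection onto $M^\perp$. Then $\Gamma=\Pi\mathbb Z^T$ is a lattice of rank $k$ and determinant $1/\det\overline M$. The subgroup $F=\omega(\overline M)$ has order at most $[\overline M:M]$, so
$$|F|/\det\Gamma\le\det M.\tag{9}$$
Since $\Gamma$ is free, the map $\Pi:\mathbb Z^T\to\Gamma$ has a homomorphic section. Composing it with $\omega$ gives a homomorphism $\phi:\Gamma\to G$ such that
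$$\omega(z)\in F+\phi(\Pi z)\qquad\text{for all }z\in\mathbb Z^T.\tag{10}$$

If $k=0$, all three claims follow by taking the progression $F$. Assume $k\ge1$. The vectors $v_i=\Pi e_i$ have length at most $1$, and $\sum_iv_iv_i^{\mathsf T}$ is the identity on $M^\perp$. In particular, $\sum_i|v_i|^2=k$.

We use a counting bound. If a lattice $\Gamma'$ of rank $r$ contains $r$ linearly independent vectors of length at most $\ell$, then
$$\#\{v\in\Gamma':|v|\le\ell\sqrt r\}\le(7\ell)^r/\det\Gamma'.\tag{11}$$
Indeed, rounding coordinates at random with respect to these vectors shows that the covering radius is at most $\ell\sqrt r/2$. The Voronoi cells of the points counted therefore lie in the ball of radius $\frac32\ell\sqrt r$. This ball has volume at most $(\frac32\ell\sqrt{2\pi e})^r\le(7\ell)^r$.

(a) Let $P=F+\phi(\{v\in\Gamma:|v|\le\sqrt k\})$. Its volume is at most $7^k\det M$, by (9) and (11). For an independent copy $\xi'$ of $\xi$ we have $\mathbb E|\Pi(\xi_T-\xi_T')|^2=k/2$. So for some fixed $\xi'$, the inequality $|\Pi(\xi_T-\xi_T')|^2\le k$ holds with probability at least $1/2$. On this event $\omega(\xi_T)\in\omega(\xi_T')+P$, by (10).

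(b) Put $\ell=\sqrt{k/u}$. At most $u$ of the $v_i$ are longer than $\ell$. Let $\Gamma'$ be the intersection of $\Gamma$ with the span of the others, and let $r$ be its rank. The lattice $\Gamma/\Gamma'$ is generated by vectors of length at most $1$, so its determinant is at most $1$. Thus $\det\Gamma'\ge\det\Gamma$. Take $P=F+\phi(\{v\in\Gamma':|v|\le\ell\})$ and apply (9)–(11).

(c) The set $\Pi(\{0,1\}^T)$ lies in $\Gamma\cap Z$, where $Z=\sum_i[0,1]v_i$ is a zonotope. Let $Q\subseteq Z$ be a half-open parallelepiped spanned by $k$ linearly independent $v_i$. Its translates by $\Gamma$ cover every point of $M^\perp$ exactly $\operatorname{Vol}(Q)/\det\Gamma$ times. Its translates by $\Gamma\cap Z$ lie in $2Z$. Hence
$$|\Gamma\cap Z|\le2^k\operatorname{Vol}(Z)/\det\Gamma.$$
For each $k$-element set $I\subseteq T$, the number $a_I=|\det(v_i:i\in I)|/\det\Gamma$ is an integer. The zonotope volume formula [15] and the Cauchy–Binet formula give
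$$\frac{\operatorname{Vol}(Z)}{\det\Gamma}=\sum_Ia_I\le\sum_Ia_I^2=\frac1{(\det\Gamma)^2}.$$
By (10) and (9), $|R(w_T)|\le|F|\,2^k/(\det\Gamma)^2\le2^k(\det M)^2$. ∎

## 6. Proofs of the theorems

**Reduction to finite groups.** For Theorems 1 and 4 we must find a relation lattice with given bounds on its corank and determinant. For this purpose we may assume that $G$ is finite and generated by the $w_i$.

To see this, replace $G$ by the subgroup that the $w_i$ generate, and pass to $G/N!G$. Since $\bigcap_NN!G=\{0\}$, the quotient map is injective on $R(w)+R(w)$ for large $N$. It then preserves $\rho(w)$, $\|\mu\|_2$ and $\|\mu*\mu\|_2$. There are only finitely many subgroups of $\mathbb Z^n$ with determinant below a given bound. So some pair $(T,M)$ occurs for infinitely many $N$, and this $M$ consists of relations in $G$ itself.

**Proof of Theorem 1.** Put $B(t)=\{\theta\in\Theta:q(\theta)\le t\}$. Then $B(t)+B(t)\subseteq B(4t)$. By Fourier inversion and (7),
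$$\rho\le\frac1{|\Theta|}\sum_{\theta\in\Theta}e^{-4q(\theta)}.$$
The terms outside $B(h)$ contribute at most $e^{-4h}\le\rho/2$. Thus
$$\frac1{|\Theta|}\sum_{\theta\in B(t)}e^{-4q(\theta)}\ge\frac\rho2\qquad\text{for all }t\ge h.\tag{12}$$
In particular, $|B(h)|\ge e^{-h}|\Theta|$.

Let $\lambda=m/h\ge2$ and $J=1+\lfloor\frac18\log_4\lambda\rfloor$. The ratios $|B(4^{j+1}h)|/|B(4^jh)|$, for $0\le j<J$, have product at most $e^h$. So there is $t\in[h,h\lambda^{1/8}]$ such that $B=B(t)$ satisfies
$$|B+B|\le e^D|B|,\qquad D=h/J=O(h/\log\lambda).$$

We have $\sum_i\delta_i(B)\le t$. Hence the set $T=\{i:\delta_i(B)\le t/m\}$ omits at most $m$ indices, and
$$\sum_{i\in T}\delta_i(B)^{4/3}\le t\,(t/m)^{1/3}\le h\lambda^{-1/6}\le\frac{6h}{\log\lambda}.$$
Thus $\Delta=O(d)$. Proposition 8 and (12) give a relation lattice for $w_T$ of corank $O(d)$ and determinant at most $e^{O(d)}/\rho$.

The converse follows from Lemma 9(a) and the pigeonhole principle. It gives one inequality in (3).

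For the other inequality, note that both sides of (3) vanish if $w=0$. Otherwise $\rho=\rho(w)\le1/2$, so $h=O(\log(1/\rho))$. Take $m=2h$, which gives $d=O(h)$, and regard $M$ as a subgroup of $\mathbb Z^n$. Its determinant is unchanged, and its corank grows by at most $2h$. Therefore $\operatorname{corank}M+\log\det M=O(h)$. ∎

**Proof of Theorem 2.** Apply Theorem 1 with $m/2$ in place of $m$. Since $m\ge4h$, this changes $d$ by a factor of at most $2$. Let $k=O(d)$ be the corank obtained, and apply Lemma 9(b) with $u=m/2$. The resulting progression omits at most $m$ terms in total. Its volume is at most
$$\Big(\frac{98k}{m}\Big)^{r/2}\frac{e^{O(d)}}{\rho}\le\Big(\frac rm\Big)^{r/2}\frac{e^{O(d)}}{\rho},$$
because $r\le k$ and $(k/r)^r\le e^k$. ∎

**Proof of Theorem 3.** Apply Lemma 9(c), first to a lattice attaining the minimum in (3), and then to the lattice of Theorem 1. ∎

**Proof of Theorem 4.** Put $N=\sum_{\theta\in\Theta}\psi(\theta)^2=|\Theta|\,\|\mu\|_2^2$. By Parseval, the hypothesis says that $\sum_\theta\psi(\theta)^4\ge N/K$. Let
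$$A=\{\theta\in\Theta:\psi(\theta)^2\ge1/(2K)\}.$$
The terms outside $A$ contribute at most $N/(2K)$ to $\sum\psi^4$, and $\psi\le1$. Hence $|A|\ge N/(2K)$.

We use the standard argument that a large spectrum has large energy. Let $\chi_\theta$ be the complex character corresponding to $\theta$, and choose $c_\theta$ of modulus $1$ with $c_\theta\,\mathbb E\chi_\theta(S)=\psi(\theta)$. Two applications of Cauchy–Schwarz give
$$\frac{|A|^2}{2K}\le\Big|\mathbb E\sum_{\theta\in A}c_\theta\chi_\theta(S)\Big|^2\le\sum_{\theta,\theta'\in A}\psi(\theta-\theta')\le\sqrt{E(A)\,N}.$$
Thus $E(A)\ge|A|^3/(8K^3)$. By Balog–Szemerédi–Gowers, there is $B\subseteq A$ with
$$|B|\ge K^{-O(1)}N,\qquad|B+B|\le K^{O(1)}|B|.$$

By (7), $q\le\frac18\log(2K)$ on $B$. With $T=[n]$ we therefore have $\sum_i\delta_i(B)^{4/3}\le\sum_i\delta_i(B)=O(\log K)$, and so $\Delta=O(\log K)$. Also,
$$\frac1{|\Theta|}\sum_{\theta\in B}e^{-4q(\theta)}\ge K^{-O(1)}\|\mu\|_2^2.$$
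Proposition 8 gives a relation lattice for $w$ of corank $O(\log K)$ and determinant at most $K^{O(1)}\|\mu\|_2^{-2}$. Lemma 9(a) now gives the required progression $P$.

Finally, let $R$ be a proper cube with $|R+R|\le K|R|$. Then $\mu$ is uniform on $R$, and the hypothesis holds by Cauchy–Schwarz. So a translate of $P$ contains a subset $R'\subseteq R$ with $|R'|\ge|R|/2$. By Ruzsa's covering lemma, $R$ is covered by $2K$ translates of $R'-R'\subseteq P-P$. The set $P-P$ lies in the progression obtained by doubling the ellipsoid of $P$, and doubling multiplies the volume by at most $e^{O(\operatorname{rank}P)}$. ∎

## 7. Sharpness and small balls

**Sharpness.** We use the example from [6]. Let $G=\mathbb Z^s$, and repeat each basis vector $b$ times, so that $n=sb$. Let $b\to\infty$, with $s\ge1$ arbitrary, and take $m=n/\log b$. Then
$$\rho=\rho(w)=b^{-(1/2+o(1))s},\qquad d\asymp s.$$

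A progression containing all but $m$ terms contains $(1-o(1))s$ of the basis vectors, so it has rank $r\ge(1-o(1))s$. The rank bound in Theorem 2 is therefore sharp up to a constant factor.

For every such $r$ with $r\le Cd$, the right side of (4) is at most $\rho^{-o(1)}$. The left side is at least $1$, so (4) cannot be improved by a factor $\rho^\varepsilon$.

After any $m$ deletions, $(1-o(1))s$ basis vectors keep at least $b/2$ copies. Hence $|R(w_T)|\ge\rho^{-2+o(1)}$, and the exponent $2$ in Theorem 3 is also sharp.

**Small balls.** Let $w\in\mathbb R^n$, and suppose that $\mathbb P(|S-x|\le1)\ge\rho$ for some $x$. Round each $w_i$, independently and without bias, to an adjacent point $w_i'$ of $n^{-1/2}\mathbb Z$. For each fixed $\xi$, the total rounding error has mean $0$ and variance at most $1/4$. So some rounding satisfies $\mathbb P(|\sum_i\xi_iw_i'-x|\le2)\ge3\rho/4$.

The interval $[x-2,x+2]$ contains at most $5\sqrt n$ grid points, so $\rho(w')\ge\rho/(7\sqrt n)$. Apply Theorem 2 to $w'$, with $\rho/(7\sqrt n)$ in place of $\rho$ throughout. All but $m$ of the $w_i$ then lie within $n^{-1/2}$ of the resulting progression.
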